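# The geometry of forested planar maps across their phase transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study large quartic planar maps weighted by their spanning forests, with a weight $u\ge-1$ per component. Their enumeration shows a phase transition at $u=0$ and an anomalous regime for $u<0$. We determine the geometry behind both phenomena. For $u\in[-1,0)$, the maps converge in the mating-of-trees sense to the $\sqrt2$-Liouville quantum gravity sphere, at the unusual scale $\sqrt{n\ln n}$. Their diameter is $n^{1/d+o(1)}$, where $d$ is the dimension of that sphere. For bounded $u=u_n\ge0$ we find the scaling limits of the same encoding in every regime. The transition takes place at $u\sim2\pi/(\sqrt3\ln n)$. Its critical window produces a one-parameter family of processes that joins the Brownian motion of the mating of trees to the Brownian snake.

**Keywords:** Tutte polynomial, planar maps, spanning forests, activities, sandpile model, Liouville quantum gravity.

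## 1. Introduction

### 1.1 Forested maps

A *planar map* is a connected graph drawn on the sphere without crossings, considered up to deformation. Our maps are rooted at a corner and *quartic*: every vertex has degree 4. We give a map $M$ the weight
$$\sum_{F}u^{\mathrm{cc}(F)-1}=T_M(1+u,1),$$
where $F$ runs over its spanning forests, $\mathrm{cc}$ counts components and $T_M$ is the Tutte polynomial. This weight is non-negative for all $u\ge-1$.

Let $f_n(u)$ be the total weight of the maps with $n$ faces. Bousquet-Mélou and Courtiel [4, 6] proved that
$$f_n(u)\sim c_u\rho_u^{-n}\times\begin{cases}n^{-3}(\ln n)^{-2}&\text{if }u\in[-1,0),\\ n^{-3}&\text{if }u=0,\\ n^{-5/2}&\text{if }u>0.\end{cases}$$
They proposed the first line as a new universality class. This leaves two questions. What does a large map of this class look like? And how does the geometry change between the second line and the third?

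### 1.2 From counting to geometry

For $u=0$, Mullin's bijection [24] encodes a map with a spanning tree by a walk in the quadrant. The walk converges to a Brownian excursion, which describes a $\sqrt2$-Liouville quantum gravity (LQG) sphere decorated by SLE$_8$ [9, 23]. This is called convergence *in the mating-of-trees sense*. Sheffield [26] and Gwynne, Kassel, Miller and Wilson [13] obtained Brownian limits for symmetric weights $T_M(y,y)$.

Much more is known for tree-weighted maps with unrestricted degrees. Their diameter exponent is found in [16]. Recent preprints establish their convergence under the Tutte embedding [18] and as metric spaces [25].

None of these works covers $u<0$. Physicists expect there a Berker–Kadanoff phase with the central charge of spanning trees, but this did not predict the logarithm [3]. On the other side, $5/2$ is the exponent of the Brownian sphere [22], which is built from a quite different object, the Brownian snake.

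### 1.3 The tour

One encoding will serve for all values of $u$. Let $M$ have $n+1$ faces, one of which, $\chi$, is marked. Let $T$ be a spanning tree and $T^*$ the dual tree. Walk counterclockwise around $T$, from corner to corner, starting at the root. After $i$ steps:

- let $X(i)$ be the height in $T$ of the current vertex;
- let $Y(i)$ be the distance in $T^*$ from $\chi$ to the current face, minus its initial value.

The *tour* $Z=(X,Y)$ is a nearest-neighbour walk with $4n-4$ steps.

An edge of $T$ is *active* if $Y$ is lower by exactly one at the second passage along it than at the first. This is Courtiel's blossoming activity [6]. We sample $(M_n,T,\chi)$ with probability proportional to $(1+u)^{\mathrm{act}(T)}$, where $\mathrm{act}$ counts active edges.

By Proposition 4 below, the law of $M_n$ is proportional to $T_M(1+u,1)$. If $u\ge0$, remove each active edge independently with probability $u/(1+u)$. This leaves a forest $F_n$, and the law of $(M_n,F_n)$ is proportional to $u^{\mathrm{cc}(F)-1}$.

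We write $Z_n=(X_n,Y_n)$ for the tour, interpolated and parametrized by $[0,1]$. Convergence of paths is in law, for the uniform topology.

### 1.4 Presentation of the theorems

Let $\mathbf e$ and $\mathbf b$ be a standard Brownian excursion and an independent Brownian bridge. Put
$$\mathbf B=(\sqrt3\,\mathbf e,\mathbf b),\qquad \kappa=\frac{\sqrt3}{2\pi},\qquad \phi(x)=\sum_{k\ge2}\phi_kx^k,\qquad \phi_k=\frac{(3k-3)!}{k!\,(k-1)!^2}.$$
Let $d$ be the Hausdorff dimension of $\sqrt2$-LQG. It lies between $3.55$ and $3.64$ (see [16]).

**Theorem 1.** *Fix $u\in[-1,0]$ and let*
$$\rho=\frac1{27}-u\,\phi\Big(\frac1{27}\Big)=\frac{1+u}{27}-\frac{u\sqrt3}{12\pi},\qquad \sigma_n^2=\begin{cases}\dfrac{2\kappa|u|}{27\rho}\,n\ln n&\text{if }u<0,\\[2mm] 2n&\text{if }u=0.\end{cases}$$

*(a) We have $Z_n/\sigma_n\to\mathbf B$.*

*(b) For the graph distance, $\ln\operatorname{diam}(M_n)/\ln n\to1/d$ in probability.*

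**Remark 1.** Measuring heights in $T^*$ from the root face turns $\mathbf b$ into a second Brownian excursion, by the re-rooting invariance of the Brownian tree. So (a) is convergence to the $\sqrt2$-LQG sphere in the mating-of-trees sense.

For $u>0$, define $\tau\in(0,1/27)$ by $u\phi'(\tau)=1$, and put $\xi=1/\ln(1/27\tau)$. As $u\to0$ we have $\xi\asymp e^{1/(\kappa u)}$.

We now define the limit in the critical window. For $\lambda>0$, consider the centred Lévy process with no Gaussian part and Lévy measure $\lambda e^{-y}y^{-2}\,dy$ on $(0,\infty)$. Let $\mathbf x$ be its excursion of duration 1, that is, its bridge cyclically shifted at the minimum. To each jump time $s$ of $\mathbf x$, with jump $\Delta_s$, attach an independent copy $\mathbf B_s$ of $\mathbf B$. Set
$$\mathbf Z^\lambda(t)=\lim_{\varepsilon\to0}\sum_{s\le t,\ \Delta_s>\varepsilon}\sqrt{\Delta_s}\;\mathbf B_s\Big(1\wedge\frac{\mathbf x_s-\inf_{[s,t]}\mathbf x}{\Delta_s}\Big).\tag{1}$$

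The *Brownian snake* is the pair $(\mathbf e,\mathbf z)$ where, given $\mathbf e$, the process $\mathbf z$ is centred Gaussian with covariance $\min_{[s,t]}\mathbf e$.

**Theorem 2.** *Let $u=u_n\ge0$ be a bounded sequence. Put $\lambda_n=\kappa un/\xi$, with $\lambda_n=0$ if $u=0$.*

*(i) Suppose $\lambda_n\to0$, and let $K_n=n\,(1-\kappa u\ln(1+un))$. In probability, one tree of $F_n$ has $(1+o(1))K_n$ vertices and all the others have $o(K_n)$. Moreover $Z_n/\sqrt{2K_n}\to\mathbf B$.*

*(ii) Suppose $\lambda_n\to\lambda\in(0,\infty)$. The ranked sizes of the trees of $F_n$, divided by $\xi$, converge to the ranked jumps of $\mathbf x$. The limit (1) exists uniformly in $t$, in probability, and $Z_n/\sqrt{2\xi}\to\mathbf Z^\lambda$.*

*(iii) Suppose $\lambda_n\to\infty$. All trees of $F_n$ have $O_P(\xi\ln\lambda_n)$ vertices. There are $\alpha_n\asymp\sqrt{un}$ and $\beta_n\asymp(un\xi)^{1/4}$ such that $(X_n/\alpha_n,Y_n/\beta_n)$ converges to the Brownian snake.*

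**Remark 2.** The window (ii) is $1/(\kappa u)=\ln n-\ln\ln n+O(1)$. If $u\ln n\to c$, the largest tree contains a fraction $(1-\kappa c)_+$ of the vertices.

**Remark 3.** By a diagonal argument, $\mathbf Z^\lambda$, suitably rescaled, tends to $\mathbf B$ as $\lambda\to0$ and to the Brownian snake as $\lambda\to\infty$. This family thus joins the encodings of the $\sqrt2$-LQG sphere and of the Brownian sphere.

The theorems have a consequence that involves no choice of activity. Sample a rooted quadrangulation with $n+1$ vertices, a sink and a recurrent sandpile configuration, with weight $(1+u)^{\mathrm{level}}$ (see [6, §1.3.3]). Fire the sink, then topple all unstable vertices in parallel, round after round.

**Corollary 3.** *The number of rounds has the law of $\max Y_n-\min Y_n$. For $u\in[-1,0]$, once divided by $\sigma_n$, it converges to $\max\mathbf e$. For configurations of minimal level ($u=-1$), the scale is $\sigma_n=\frac23\sqrt{n\ln n}$. For fixed $u>0$, the number of rounds is of order $n^{1/4}$.*

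### 1.5 Organization of the paper

Section 2 recalls the combinatorics of blossoming trees.

Section 3 proves Theorem 2 by gluing the tours of the trees of $F_n$ along a Galton–Watson tree. The second coordinate of (1) is the label process of a Lévy looptree in the sense of Kortchemski and Marzouk [19]. Case (i) is related to the condensation in Cauchy trees studied in [20].

Sections 4 and 5 prove Theorem 1. The main idea is that the model with $u<0$ is obtained from the model with $u=0$ by erasing certain near-loops of the tour. Erasure divides the length by a logarithm but removes nothing macroscopic, as for loop-erased walk in dimension four [21]. For $u=-1$, such pruned trees were enumerated in [5, 6]. To reach distances, we combine the strong-coupling method of [12] with a proof that the erased loops are too sparse to change the distance exponent.

Throughout, $c$ and $C$ are positive constants, $O_P$ denotes a bound in probability, and "w.h.p." means with probability tending to 1.

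## 2. Blossoming trees

Cut each edge outside $T$ into two *legs*. A leg is a *leaf* if crossing it lowers $Y$, and a *bud* otherwise. We obtain a *blossoming tree*: a quartic plane tree rooted at a corner, with $n$ leaves and $n$ buds. Each blossoming tree comes from exactly one triple $(M,T,\chi)$. One recovers it by matching buds with leaves like parentheses on a circle.

The *charge* of a subtree is its number of leaves minus its number of buds. An edge is active exactly when the subtree beyond it has charge 1.

**Proposition 4** ([6, §5.4]). *Fix $M$ and $\chi$. The map $(T,A)\mapsto T\setminus A$, where $A$ is a set of active edges of $T$, is a bijection onto the spanning forests of $M$. In particular $\sum_T(1+u)^{\mathrm{act}(T)}=T_M(1+u,1)$.*

A *branch* is either a leg, or an edge leading to a vertex that carries three branches. For $k\ge2$, there are $\phi_k$ branches of charge 1 with $k$ leaves, and $4(1-1/k)\phi_k$ blossoming trees with $k$ leaves [6, §3.5]. Both have $k-1$ vertices. By Stirling's formula, $27^{1-k}\phi_k=\kappa k^{-2}+O(k^{-3})$.

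In a uniform object of either kind, the shape is a conditioned Galton–Watson tree, and the leaves form an independent uniform subset of the legs. Call $\omega=\sqrt k+\max|Z|$ its *extent*. Aldous's theorem [2], the height bound of [1] and the corresponding facts for simple random walk bridges give
$$Z/\sqrt{2k}\to\mathbf B\quad(k\to\infty),\qquad \mathbb E\,e^{c\omega^2/k}\le C.\tag{2}$$

Suppose that a tour, or a concatenation of tours of branches, has made $i$ steps, crossed $\ell$ leaves and completed $\Lambda$ branches. It has crossed $2\ell+Y(i)$ legs. This is also twice the number of edges entered, up to an error $O(1+X(i)+\Lambda)$. Hence
$$|i-4\ell|\le C\,(1+|Z(i)|+\Lambda).\tag{3}$$
So we may measure time by counting leaves.

*Proof of Corollary 3.* Fix the quadrangulation dual to $M$, with sink $\chi$. Let $g$ be a function from its vertices to $\mathbb N$ that vanishes only at $\chi$. Let $N_v$ count the edges from $v$ to level $g(v)-1$. Assume $N_v\ge1$ for all $v\ne\chi$. By bipartiteness, no edge lies within a level.

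The dual of a forest $T\setminus A$ is a connected subgraph containing $T^*$. Its other edges join vertices whose depths in $T^*$ differ by one. So the depth in $T^*$ is the distance to $\chi$ in this subgraph. By Proposition 4, the trees with depth function $g$ therefore have total weight
$$\prod_{v\ne\chi}\frac{(1+u)^{N_v}-1}{u}=\prod_{v\neq\chi}\ \sum_{j=0}^{N_v-1}(1+u)^j .$$

On the sandpile side, each $v$ topples in round $g(v)$ exactly when the following holds. Its number of grains is its number of edges to higher levels, plus some $j\in\{0,\dots,N_v-1\}$. The level of the configuration is the sum of these $j$. So the toppling times have the same law as the depths. We conclude by Theorems 1 and 2, since the range of $\mathbf b$ has the law of $\max\mathbf e$. ∎

## 3. When $u>0$

### 3.1 Pieces and words

Cut the blossoming tree at the edges of $T\setminus F_n$, leaving a leaf on the side of the root at each cut. We obtain *pieces*, one for each tree of $F_n$. The *size* of a piece is its number $k$ of leaves.

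The pieces form a plane tree, the *genealogy*. A piece of size $k$ has $k$ children in it, which are pieces or true leaves. Given the genealogy, the pieces are independent and uniform. The root piece is a blossoming tree, and the others are branches of charge 1.

Each piece $v$ has its own tour $Z_v$. Let $\vartheta_v(i)$ be the number of its steps completed at time $i$. Then
$$Z(i)=\sum_v Z_v(\vartheta_v(i)),\tag{4}$$
where the sum is over the current piece and its ancestors.

Put $\mu(k)=u\phi_k\tau^{k-1}$ for $k\ge2$, and give the remaining mass to $0$. The law $\mu$ has mean 1, so $\mu(0)\ge1/2$. Stirling's formula gives
$$\mu(k)=\big(\kappa+O(1/k)\big)\frac{u}{k^2}e^{-(k-1)/\xi},\qquad \kappa u\ln\xi=1+O(u),\qquad \operatorname{Var}\mu\asymp u\xi\ge c.\tag{5}$$
The genealogy is a $\mu$-Galton–Watson tree conditioned to have $n$ leaves and biased by $1-1/k_0$, where $k_0$ is the size of the root piece. The bias lies in $[1/2,1]$, so it does not affect statements in probability.

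The *free word* is a sequence of independent letters of law $\mu$, stopped at its $n$th zero. Let $W$ be the walk with steps $k-1$, with time measured by the number of zeros read. Cutting after each zero splits the word into $n$ independent *batches*.

The increment of $W$ over a batch is centred, with variance $\operatorname{Var}\mu/\mu(0)$. Its characteristic function is
$$\frac{e^{-it}\mu(0)}{\mu(0)+\sum_{k\ge2}\mu(k)(1-e^{it(k-1)})}.$$
By (5), its modulus is at most
$$\exp\big(-cu\min(\xi t^2,|t|)\big),\qquad |t|\le\pi.\tag{6}$$

We use the cycle lemma in the following form. Condition the free word so that $W$ ends at $-j$. Shift it cyclically at the first visit of a uniform one of its $j$ lowest levels. The result is the depth-first word of $j$ Galton–Watson trees conditioned to have $n$ leaves in all.

### 3.2 Ancestral lines

Whether a letter is an ancestor of a later one depends only on the part of the word between them. So the notion makes sense in any word. A *chain* is a sequence of pieces, each of which is the parent of the next.

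Extend the free word to the left by independent batches. By time reversal, the successive ancestors of a given letter are independent. Each has size $k$, and is left through its $j$th child, with probability $\mu(k)$, for $1\le j\le k$ (see [10]).

A piece is *big* if its size is at least $\xi+2$.

**Lemma 5.** *Let $1\le A\le\xi+2$. In the free word, uniformly over the chains with no big piece, the total extent of the pieces of size at most $A$ is $O_P\big(\sqrt A\,\ln(2+un/A)\big)$.*

*Proof.* Let $a=2^{-j}A$, and call *class $j$* the sizes in $(a/2,a]$. By (5), an ancestor is in class $j$ with probability at most $Cu$, and is big with probability at least $cu$. So the number of class-$j$ ancestors met before the first big one has a geometric tail, uniformly in all parameters. By (2), their total extent divided by $\sqrt a$ has a uniform exponential tail.

The expected number of class-$j$ pieces is at most $C2^jun/A$. We take a union bound over the last class-$j$ piece of the chain. Except with probability $Ce^{-t-j}$, class $j$ contributes at most $C\sqrt a\,(t+j+\ln(2+un/A))$ to every chain. It remains to sum over $j$. ∎

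### 3.3 A giant tree: proof of Theorem 2(i)

Write $b=un$ and $K=K_n$. If $b\le1/n$, then w.h.p. no edge is cut and (2) applies. So assume $b>1/n$. By (5), $K=\kappa b\ln(\xi/(1+b))+O(b)$. It follows that $u\to0$, $b=o(K)$, $K=o(\xi)$ and $K\ge cn/\ln n$.

**1. The free word.** Fix $\varepsilon>0$. A letter larger than $\varepsilon K$ occurs with probability $O(b/K)$. If such letters are deleted, the final value of $W$ has mean
$$-(1+o(1))\,\kappa b\ln(\xi/K)=-(1+o(1))K$$
and variance $O(bK+n)=o(K^2)$. So $W(nt)/K\to-t$ uniformly, in probability.

Still with large letters deleted, take $s=\ln(K/b)/(2\varepsilon K)$. The centred increment of $W$ over either half of the word has log-Laplace transform at $s$ at most
$$C\big(bs^2Ke^{s\varepsilon K}+ns^2\big)=o(1).$$
So it exceeds $K/3$ with probability at most $C(b/K)^{1/(6\varepsilon)}$.

**2. The conditioning forces a large letter.** Take $\varepsilon=1/18$. Suppose that $W$ ends at $-1$ and no letter exceeds $\varepsilon K$. Then one half of the word deviates as in step 1. The other half must take a prescribed value, which has probability at most $C/b$ by (6). So this event has probability $O(b^2/K^3)=o(b/K^2)$.

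Every other word ending at $-1$ arises by inserting a letter $k>\varepsilon K$ into a word $w$ with $n$ zeros. The value of $k$ is determined by $w$, and there are $|w|$ positions. Insertion multiplies the probability by $\mu(k)\le Cu/K^2$. Conversely, the typical words $w$ of step 1 produce distinct words, of total probability at least $cb/K^2$.

Hence, up to an event of vanishing probability, the conditioned word is obtained from a word $w$ whose law has density at most $C|w|/n$. This density is bounded in $L^2$. So step 1 and Lemma 5 apply to $w$. The inserted letter is $(1+o(1))K$, and all the others are $o(K)$.

**3. The tour.** After the cyclic shift, the giant piece appears at time $o(n)$. From then on, $W(nt)=K(1-t)+o(K)$. So a fraction $t+o(1)$ of its children has been visited at time $nt$.

Apart from the giant, an ancestral line consists of at most three chains of $w$. By Lemma 5 with $A=\varepsilon K$ and $\varepsilon$ arbitrarily small, these contribute $o(\sqrt K)$ to (4). We conclude by (2) and (3). ∎

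### 3.4 The critical window: proof of Theorem 2(ii)

The first step also covers case (iii). Put $H^2=n\operatorname{Var}\mu/\mu(0)$, so that $H\asymp\xi\sqrt{\lambda_n}$.

**1. The walk $W$.** In case (ii), the characteristic function and (5) show that the free walk $W/\xi$ converges to the Lévy process of Section 1.4. In case (iii), a batch has third absolute moment $O(u\xi^2)$, so $W/H$ converges to Brownian motion. In both cases, (6) and Fourier inversion give a uniform local limit theorem.

Condition $W$ to end at $-j$, where $j=o(H)$. Any fixed proper fraction of the word then has a bounded density with respect to the free law. This density converges to a continuous function of the rescaled increment. So the conditioned walk converges to the corresponding bridge. The bridge has a unique minimum, at which it is continuous [27]. So the shifted walk converges to $\mathbf x$ in case (ii), and to $\mathbf e$ in case (iii).

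Taking $j=1$ shows that $k_0=o(H)$ in probability. We now condition on $k_0$, which removes the bias, and apply the above with $j=k_0$. The root piece has extent $o(\sqrt H)$ and is negligible. An ancestral line consists of at most three chains, each lying in one half of the word. So Lemma 5 applies to it.

**2. The large pieces.** In case (ii), w.h.p. every batch has $O(\ln n)$ letters, and none has two letters larger than $\xi^{2/3}$. The jumps of $\mathbf x$ are therefore the limits of the rescaled sizes of the pieces.

The number of visited children of a piece is the drop of the running minimum of $W$ since that piece, capped at its size. By (2) and (3), the contribution to (4) of the pieces larger than $\varepsilon\xi$, divided by $\sqrt{2\xi}$, converges to the finite sum in (1).

**3. The small pieces.** The number of big pieces is tight. By Lemma 5, the pieces of size at most $\varepsilon\xi$ contribute $O_P(\sqrt{\varepsilon\xi}\,\ln(1/\varepsilon))$ to (4), uniformly in time. This bound passes to the limit for the pieces with sizes in $(\varepsilon'\xi,\varepsilon\xi]$. So the sums in (1) are uniformly Cauchy in probability, and $Z_n/\sqrt{2\xi}$ converges to their limit. ∎

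### 3.5 The Brownian snake: proof of Theorem 2(iii)

Write $\lambda=\lambda_n$. We prove estimates for the free word and transfer them to the two halves of the conditioned word.

Consider an ancestor of size $k$ that is left through its $j$th child. Let $R=k-j$, and let $(D,G)$ be the position of its own tour just before its $j$th leaf. Up to the root piece, the values of $W$, $X$ and $Y$ at a letter are the sums of $R$, $D$ and $G$ over its ancestors.

By (2) and (5),
$$\mathbb ER\asymp u\xi,\qquad \mathbb ED\asymp u\sqrt\xi,\qquad \mathbb EG^2\asymp u\xi .$$
Moreover $\mathbb EG=0$, because reflecting the piece changes $G$ into $-G$. We set
$$q=\mathbb ED/\mathbb ER,\qquad \alpha_n=qH,\qquad \beta_n^2=H\,\mathbb EG^2/\mathbb ER.$$

**1. Concentration along a line.** Let $V$ be any of $(R-\mathbb ER)/\xi$, $(D-qR)/\sqrt\xi$ and $G/\sqrt\xi$. Since $2\omega/\sqrt\xi\le k/\xi+\omega^2/k$, we get from (2) and (5) that $\mathbb EV^2e^{|sV|}\le Cu$ for small $|s|$. Hence $\mathbb Ee^{sV}\le e^{Cus^2}$.

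Let $1\le r\le x\le y$. Split the list of ancestors of a given letter into groups of $\lceil x/u\rceil$ terms, and apply Bernstein's inequality to the first $Cy/x$ groups. Except with probability $C(y/x)e^{-cr^2/x}$, the following holds in the initial part of the list where $\sum R\le y\xi$:
$$\text{every run with }\textstyle\sum R\le x\xi\ \text{ has }\ |\sum G|+|\sum(D-qR)|\le Cr\sqrt\xi.\tag{7}$$

**2. The first coordinate.** There are $O_P(\lambda)$ big pieces. By Lemma 5, (2) and (5), every piece has extent $O_P(\sqrt\xi\ln\lambda)$ and size $O_P(\xi\ln\lambda)$, uniformly. The same bounds hold for the totals along a chain with no big piece.

Up to such errors, an ancestral line consists of at most three runs. They lie in the lists of a big piece and of the last letters of the two halves. Apply (7) to all these lists, with $x=y=\lambda^{0.6}$ and $r=\lambda^{0.4}$. We get
$$\sup|X-qW|=O_P(\sqrt\xi\,\lambda^{0.4})=o(\alpha_n).$$
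So $X_n/\alpha_n$ and $W/H$ converge to the same excursion $\mathbf e$.

**3. Tightness of the second coordinate.** For $2^p\le\lambda$, cut the word into $2^p$ windows with equal numbers of zeros, up to rounding. Let $t$ be large. By Bernstein's inequality for the batches, $W$ oscillates by at most $t\xi\sqrt\lambda\,2^{-p/3}$ in all these windows, for all $p$. The failure probability tends to 0 as $t\to\infty$, uniformly in $n$.

The increment of $Y$ over a window is the difference of the sums of $G$ along two lines, up to the extent of one piece. These lines run from the ends of the window to their common ancestor. On each of them, $\sum R$ is bounded by the oscillation of $W$.

Apply (7) at the ends of the windows, with
$$x=t\sqrt\lambda\,2^{-p/3},\qquad y=t\sqrt\lambda,\qquad r=t\lambda^{1/4}2^{-p/8}.$$
The total failure probability is at most $C\sum_p2^{4p/3}\exp(-ct2^{p/12})$. So the increments of $Y$ at level $p$ are at most
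$$Ct\beta_n2^{-p/8}+O_P(\sqrt\xi\ln\lambda).$$
At the last level we also apply (7) to the big pieces, which bounds the oscillation inside each window. Summing over the $O(\ln\lambda)$ levels proves that $Y_n/\beta_n$ is tight.

**4. The limit.** Fix $p$. Read backwards, a free window is a sequence of independent ladder excursions of $W$, each ending with an ancestor of its last letter. Their number is of order $m=H/\mathbb ER$. By step 1 and Donsker's theorem for triangular arrays, $\sum G/\beta_n$, viewed as a function of $\sum R/H$, converges to a Brownian motion.

This Brownian motion is independent of the limit of $W$. To see this, condition on the excursions deeper than $\varepsilon H$ and on their ranks. There are $O_P(1)$ of them. Each of the others is conditioned to avoid an event $E$ of probability $O(1/m)$. Since $\mathbb EG^4=O(u\xi^2)$, we have $\mathbb E[G^2;E]=o(\mathbb EG^2)$ and $m\,\mathbb E[|G|;E]=o(\beta_n)$. So the conditioning does not change the Brownian limit. As $\varepsilon\to0$, the deep excursions and their ranks determine the limit of $W$.

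Distinct windows are independent. Under the conditioned law, all windows but one have a density that depends only on $W$. The remaining window can be taken arbitrarily short, and is then negligible by step 3.

Finally, consider the ancestors of a letter that lie in a given earlier window. Up to one piece, they are those ancestors of the end of that window which sit below the later minimum of $W$. So in the limit, $Y$ is obtained by running independent Brownian motions along the branches of the tree coded by $\mathbf e$. This is the Brownian snake. ∎

## 4. When $u\le0$: the tour

### 4.1 Pruning

Fix $u\in[-1,0]$. Take an infinite word of independent letters, uniform in $\{\text{vertex},\text{leaf},\text{bud}\}$. Read in depth-first order, it encodes a sequence of independent branches.

Mark each vertex independently with probability $|u|$. A *lens* is a sub-branch of charge 1 whose first vertex is marked. *Pruning* replaces every maximal lens by a leaf. It changes none of the remaining charges.

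**Lemma 6.** *Let $\mathsf t$ be a branch with $|\mathsf t|$ letters, $\ell$ of which are leaves. A pruned branch equals $\mathsf t$ with probability*
$$3^{-|\mathsf t|}(27\rho)^{\ell}(1+u)^{\mathrm{act}(\mathsf t)}.$$
*Given the pruned branches, the objects that their leaves replace are independent and identically distributed. Each has $k\ge2$ leaves with probability $|u|\phi_k27^{-k}/\rho$.*

*Proof.* We obtain $\mathsf t$ exactly when two conditions hold. Its vertices of charge 1 are unmarked, and each of its leaves was originally a leaf or a lens. For each leaf, these possibilities have total weight $\frac13+|u|\sum_k\phi_k3^{2-3k}=9\rho$. ∎

Let $Z$ now be the concatenation of the tours of the pruned branches, and let $\Lambda(i)$ count the branches completed at time $i$. Let $B$ and $B'$ be independent Brownian motions, and let $\underline B$ be the running minimum of $B$.

**Lemma 7.** *Locally uniformly in $t$,*
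$$\sigma_n^{-1}(X,Y,\Lambda)(4nt)\to\big(\sqrt3(B-\underline B),\,B',\,-\sqrt3\,\underline B\big)(t),$$
*and $nt+o(n)$ leaves are crossed by time $4nt$. The longest lens meeting the first $N$ letters has length $o(N)$ in probability.*

*Proof.* For $u=0$ this is the classical invariance principle for Galton–Watson forests [10]. The offspring variance is 2, two thirds of the letters are legs, and the legs carry independent signs.

Let $u<0$. Let $i_m$ be the time at which the pruned tour crosses its $m$th leaf. Let $k_m$ be the number of leaves of the object that this leaf replaces. The pruned process is the unpruned one sampled at increasing times, and $i_m$ corresponds to the time
$$\Theta_m=i_m+4\sum_{j\le m}(k_j-1).$$

Almost surely, the unpruned process is $O(t^{2/3})$ at time $t$, and $\sum_{j\le m}k_j=m^{1+o(1)}$. By (3), $|i_m-4m|=O(\Theta_m^{2/3})$. Hence $i_m\sim4m$.

By Lemma 6, $\mathbb P(k_1=k)\sim\kappa|u|/(27\rho k^2)$. The weak law of large numbers for such tails gives $\Theta_{\lfloor nt\rfloor}/(2\sigma_n^2)\to t$ in probability. The convergence is locally uniform by monotonicity. The first claims now follow from the case $u=0$. The last one holds because $\max_{j\le m}k_j=O_P(m)$, whereas $\Theta_m$ is of order $m\ln m$. ∎

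### 4.2 The spine

Mark a uniform leaf of the blossoming tree of $M_n$. Let $h$ be the number of vertices on the path from the root to this leaf, which we call the *spine*.

Each spine vertex gives a *cell*, made of its side branches and of the position of the spine among them. An ordinary cell has two branches and three possible positions. The first cell has three branches and four possible positions.

Now take independent random cells, with pruned branches and uniform positions. Let $J_i$ be the charge of the first $i$ cells. Let $E_h$ be the event that the first $h$ cells have $n-1$ leaves and charge $-1$. On $E_h$, the $i$th spine edge is active exactly when $J_i=-1$. Put
$$w_m=(1+u)^{\#\{i\le m:\ J_i=-1\}}.$$

By Lemma 6, the measure $\sum_h\mathbb E[w_{h-1}\mathbf 1_{E_h};\,\cdot\,]$ gives each marked tree the mass $\frac14\rho^{n-1}(1+u)^{\mathrm{act}}$. It is therefore proportional to the law we study.

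For $u<0$, it is shown in [6, §§7.4–7.5] that $F(z)=\sum f_n(u)z^n$ is analytic in a $\Delta$-domain, in which
$$F''(z)+\frac4u\sim\frac{72\sqrt3\,\pi\rho}{u^2\ln(1-z/\rho)}\qquad(z\to\rho).$$
The transfer theorem then gives the total mass:
$$\sum_h\mathbb E[w_{h-1}\mathbf 1_{E_h}]=\tfrac14\rho^{n-1}[z^{n-1}]F''\sim\frac{\kappa\gamma_n}{n},\qquad \gamma_n=\frac{27\rho}{(\kappa u\ln n)^2}.\tag{8}$$
For $u=0$, the total mass is $(n-1)27^{1-n}\phi_n$, so it has the same form with $\gamma_n=1$.

Let $J'_i$ be the charge of $i$ ordinary cells, and put $w'_m=(1+u)^{\#\{1\le i\le m:\ J'_i=0\}}$.

**Lemma 8.** *For $u<0$, we have $\mathbb Ew'_m\sim1/(2\kappa|u|\ln m)$ and $\mathbb Ew_m\sim27\rho\,\mathbb Ew'_m$.*

*Proof.* Pruning preserves charges. So the characteristic function $\psi$ of the charge of a branch satisfies $3\psi=\psi^3+2\cos t$. Hence $\psi(t)=2\cos((\pi+t)/3)$ on $[0,\pi]$. Put
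$$P(s)=\sum_{i\ge1}s^i\,\mathbb P(J_i=-1)=\frac1\pi\int_0^\pi\frac{s\psi^3\cos t}{1-s\psi^2}\,dt,$$
$$Q(s)=\sum_{i\ge1}s^i\,\mathbb P(J'_i=0)=\frac1\pi\int_0^\pi\frac{s\psi^2}{1-s\psi^2}\,dt .$$
As $s\to1$, we have $Q(s)\sim2\kappa\ln\frac1{1-s}$. Since $1-\psi\cos t=(1-\psi^2)(2-\psi^2)/2$, dominated convergence gives
$$P(s)-Q(s)\to-\frac1{2\pi}\int_0^\pi\psi^2(2-\psi^2)\,dt=1-\frac{9\sqrt3}{4\pi}=\frac{27\rho-1}{u}.$$

Expanding the products $\prod(1+u\mathbf 1_{\{\cdot\}})$, we find
$$\sum_ms^m\mathbb Ew'_m=\frac1{(1-s)(1-uQ)},\qquad \sum_ms^m\mathbb Ew_m=\frac{1+u(P-Q)}{(1-s)(1-uQ)}.$$
Both sequences are monotone, so Karamata's Tauberian theorem applies. ∎

Thus the factor $(\ln n)^{-2}$ in $f_n(u)$ consists of one logarithm for each end of the spine.

### 4.3 Proof of Theorem 1(a)

**1. Independent cells.** A block of cells defines two paths, the parts of the tour on the left and on the right of the spine. We rescale time by $4n$ and space by $\sigma_n$. A cell has on average one branch on each side. So by Lemma 7, the paths of a block of $(s+o(1))\sigma_n$ cells converge to a limit that does not depend on $u$.

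The rescaled number of leaves and charge of this block converge to $(\zeta,B'(\zeta))$, where $\zeta$ is the hitting time of $-2s/\sqrt3$ by $B$. Let $p_s$ be twice the density of this pair.

For one cell, the pair (leaves, charge$/2$) takes the values $(1,0)$, $(2,1)$ and $(3,1)$, so it is aperiodic. For aperiodic lattice vectors, such convergence in law implies the uniform local limit theorem [7]. So the block has $\ell$ leaves and even charge $j$ with probability
$$\frac{p_s(\ell/n,j/\sigma_n)+o(1)}{n\sigma_n}.\tag{9}$$
A direct computation gives
$$p_s(1,0)=\frac{2s}{\sqrt3\,\pi}e^{-2s^2/3},\qquad\int_0^\infty p_s(1,0)\,ds=\kappa.$$

Condition the block on $\ell=n+o(n)$ and $j=o(\sigma_n)$. By (9), the density of its first fraction $1-\varepsilon$ converges to a bounded continuous function. Its last fraction $\varepsilon$ has a bounded density, so its paths are small when $\varepsilon$ is. The conditioned paths therefore converge to a law $\mathbb Q_s$ that does not depend on $u$.

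**2. The weight is carried by the ends of the spine.** Fix $s>0$. Let $h=\lfloor s\sigma_n\rfloor$ and $m=\lfloor\sigma_n/\ln^2n\rfloor$. On $E_h$, we have $J_i=-1$ exactly when the last $h-i$ cells have charge 0. So $w_{h-1}=w_{h_1}w'_{h_2}$, where $h_1+h_2=h-1$, both are close to $h/2$, and $w'$ is read from the last cell. Now
$$0\le w_mw'_m-w_{h_1}w'_{h_2}\le(w_m-w_{h_1})\,w'_m+w_m\,(w'_m-w'_{h_2}).$$

By Lemma 8, $\mathbb Ew_mw'_m\sim\gamma_n$, and each term on the right has expectation $o(\gamma_n)$. Each term leaves at least $h/4$ cells free. By (9), its expectation on $E_h$ is therefore $o(\gamma_n/(n\sigma_n))$. So we may replace $w_{h-1}$ by $w_mw'_m$.

**3. The ends are invisible.** Say that a block of $m$ cells is *large* if one of its rescaled paths has duration or oscillation above $\varepsilon$. By step 1, the number of large blocks among $\sigma_n/m$ independent ones is tight. So a block is large with probability $O(m/\sigma_n)=O(\ln^{-2}n)$. The same bound covers the extra branch of the first cell.

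This probability is $o(\mathbb Ew'_m)$. So even under the weight $w_mw'_m$, the two end blocks are negligible. By (9), this remains true on $E_h$. Given the end blocks, the middle cells form a conditioned block as in step 1.

**4. Conclusion.** Let $\Phi\ge0$ be bounded and continuous. Steps 1–3 give
$$\mathbb E\big[w_{h-1}\mathbf 1_{E_h}\Phi(Z_n/\sigma_n)\big]=\frac{\gamma_n}{n\sigma_n}\big(p_s(1,0)\,\mathbb Q_s(\Phi)+o(1)\big).$$
Sum over $h$, and use Fatou's lemma and (8). For the tour of $M_n$ we obtain
$$\liminf_n\mathbb E\,\Phi(Z_n/\sigma_n)\ge\frac1\kappa\int_0^\infty p_s(1,0)\,\mathbb Q_s(\Phi)\,ds .$$
The right side defines a probability measure, so $Z_n/\sigma_n$ converges to it. This limit is the same for all $u\in[-1,0]$. For $u=0$ it is the law of $\mathbf B$, by (2). ∎

The proof also gives the following fact, which we need below. Under the law of the marked tree, any $o(\sigma_n)$ cells that follow the first $m$ are asymptotically independent random cells, in total variation. This follows from step 2 and (9).

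## 5. When $u\le0$: distances

In this section, time counts the letters of the unpruned word. Let $(L,Y)$ be the walk with steps $(2,0)$ for a vertex, $(-1,-1)$ for a leaf and $(-1,1)$ for a bud. Its steps are independent and centred, with uncorrelated coordinates.

A lens has the same increment as a leaf. So the walk of the pruned word is $(L,Y)$ restricted to the *surviving* times, those that are not interior to a lens.

### 5.1 The upper bound

Take a planar Brownian motion with independent coordinates. The *mated-CRT graph* has the integers as vertices. It joins $i<j$ if, for one coordinate, the minima over $[i-1,i]$ and $[j-1,j]$ are both at most the minimum over $[i,j-1]$. Its restriction to $\{1,\dots,K\}$ has diameter at most $K^{1/d+\varepsilon}$, except with probability smaller than any power of $K$. This is [11, Theorem 1.15], with the exponent identified in [16].

For an interval of times $J$, we define a graph $\Gamma(J)$. Its vertices are the times of $J$ that are not interior to a lens contained in $J$. We join consecutive vertices. We also join two vertices if one coordinate takes the same value at both and is strictly larger at all vertices between them.

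If the ends of $J'\subset J$ are vertices of $\Gamma(J)$, then $\Gamma(J')$ is an induced subgraph of $\Gamma(J)$. Put
$$\Delta(I)=1+\max_{J\subset I}\operatorname{diam}\Gamma(J).$$

**Lemma 9.** *For every $\varepsilon>0$, the probability that $\Delta([0,N])>N^{1/d+\varepsilon}$ is smaller than any power of $N$.*

*Proof.* Cut $[0,Km)$ into $K$ blocks $I_1,\dots,I_K$ of length $m$. For a union of consecutive blocks, let $\Xi$ be one plus the largest diameter of the graphs $\Gamma(J)$, with $J$ inside this union, once each block is contracted to a point.

Let $i$ maximize $\Delta(I_i)$. Splitting $J$ at the block $I_i$ gives
$$\Delta([0,Km))\le(\Xi_{<i}+1+\Xi_{>i})\,\Delta(I_i).$$
For each fixed $i$, the two factors are independent. So
$$\mathbb E\Delta([0,Km))^p\le\mathbb E\Delta([0,m))^p\ \sum_{i=1}^K\mathbb E(\Xi_{<i}+1+\Xi_{>i})^p .$$

Let $m\to\infty$ with $K$ fixed. The walk converges to Brownian motion, and all lenses have length $o(m)$ by Lemma 7. For non-consecutive blocks, the inequalities defining a mated-CRT edge are almost surely strict. Both coordinates decrease by unit steps and increase by at most 2. So each such edge between two blocks contained in $J$ eventually yields an edge of $\Gamma(J)$, simultaneously for all $J$.

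In the limit, $\Xi$ is thus at most 3 plus the largest diameter of the mated-CRT graph on a subinterval of $\{1,\dots,K\}$. Hence, for $K$ large and then $m$ large, the sum above is at most $K^{1+p(1/d+\varepsilon/2)}$. Iterating gives
$$\mathbb E\Delta([0,N])^p\le CN^{1+p(1/d+\varepsilon/2)}.$$
Since $p$ is arbitrary, Markov's inequality concludes. ∎

By Lemma 6, the blossoming tree of $M_n$ consists of four pruned branches, conditioned to have $n$ leaves and charge 0. This event has probability $9\rho^n(n+1)f_{n+1}(u)\ge n^{-3}$. Given the event, the unpruned length is at most $N=n\ln^2n$ w.h.p.

Send each surviving time to the vertex of $M_n$ that carries the next letter. The ends of an edge of $\Gamma$ are then sent to vertices joined by at most two edges and one line of successive last children. A line of $j$ last children starts at a given letter with probability $O(3^{-j})$. So all these lines are shorter than $\ln^2N$, except with superpolynomially small probability. Lemma 9 now gives $\operatorname{diam}M_n\le n^{1/d+o(1)}$ in probability.

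### 5.2 Sparse shortcuts in the continuum

Pruning a lens reconnects the edges that entered it, and so creates shortcuts. We control them in the continuum.

Let $\mathbf h$ be a $\sqrt2$-quantum cone in its circle-average embedding, and let $\mathsf D$ be its metric [14]. Let $\eta$ be an independent space-filling SLE$_8$, parametrized by quantum area, with $\eta(0)=0$. In the unit disk, $\mathbf h$ is a whole-plane Gaussian free field (GFF) plus $-\sqrt2\ln|z|$. We use four known facts.

- **(F1)** [9] The boundary lengths $(\mathbf L,\mathbf Y)$ of $\eta$ form a Brownian motion with independent coordinates. If one coordinate takes the same value at $s$ and $t$, and no smaller value in between, then $\eta(s)=\eta(t)$.
- **(F2)** [17] The curve $\eta$ is locally Hölder for $\mathsf D$, with any exponent below $1/d$.
- **(F3)** [8, Proposition 3.1] For the whole-plane GFF, consider the $\mathsf D$-distances across or around two fixed annuli, translated and dilated together. Their ratio has a tail that decays faster than any power.
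- **(F4)** [15, Lemma 2.4] Up to parametrization, $\eta$ is a function of a second whole-plane GFF, defined modulo a fixed constant. The excursions of $\eta$ in an open set are determined by this field in any neighbourhood of the set.

Call $\eta([s,t])$ a *$\delta$-set* if
$$|\mathbf L_t-\mathbf L_s|,\quad |\mathbf Y_t-\mathbf Y_s|,\quad \mathbf L_s-\min_{[s,t]}\mathbf L$$
are all at most $\delta\sqrt{t-s}$. This property is local. It is also unchanged when a constant is added to the field, since boundary lengths scale like square roots of areas.

Fix $\varepsilon$, $K$ and $\delta$. Let $a(z,r)$ be the $\mathsf D$-distance from the disk $B(z,r)$ to the complement of $B(z,2r)$. A *trip* is a sequence of ordinary paths, each charged its $\mathsf D$-length, and of free jumps between two points of a $\delta$-set.

We say that $(z,r)$ is *$k$-good* if the following holds. Every trip across this annulus, whose $\delta$-sets have Euclidean diameters in $(rK^{-k-1},r/K]$, costs at least $K^{-\varepsilon k}a(z,r)$.

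**Lemma 10.** *For $\varepsilon>0$ and $r<1/4$, there are $K$ and $\delta$ such that, for every $k$, the pair $(0,r)$ is $k$-good with probability at least $1-\varepsilon$.*

*Proof.* Goodness depends only on the two fields near the annulus. By absolute continuity, we may replace $\mathbf h$ by a whole-plane GFF. The probability $q_k$ of not being $k$-good then depends on neither $z$ nor $r$. It suffices to show that $q_k\le K^{-6}$ for all $k$, when $K$ is large and $\delta=\delta(K)$ is small. Clearly $q_0=0$.

**1. There is no $0$-set with $s<t$.** Choose a rational time in $(s,t)$. From it, run the Brownian motion forwards and backwards until $\mathbf L$ has dropped by $x$. As $x$ varies, the two values of $\mathbf Y$ form independent Cauchy processes. A $0$-set would force their difference, or its left limit, to vanish at some $x>0$. This is impossible, because points are polar for the symmetric Cauchy process.

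By compactness, a given bounded region contains no $\delta$-set larger than a given diameter, with probability tending to 1 as $\delta\to0$.

**2. One step of the induction.** Let $r'=r/K$. The *children* of $(z,r)$ are the $O(K^2)$ pairs $(z',r')$, with $z'$ on a grid of mesh $r'/4$ in $B(z,2r)$. In the annulus of $(z,r)$, choose ten concentric rings of width $r/21$, separated by gaps of the same width. Consider the following event.

- No $\delta$-set with diameter in $(r'/K,r']$ meets $B(z,2r)$.
- For each child, $B(z',3r')\setminus B(z',2r')$ contains a circuit around $z'$ of length at most $K^{\varepsilon/2}a(z',r')$.
- The distance across the middle third of each ring is at least $K^{-\varepsilon/2}a(z,r)$.

By (F3) and step 1, this event fails with probability at most $K^{-6}/2$, for $K$ large and then $\delta$ small.

Suppose that it holds, and that all children centred within distance $r'$ of some ring are $(k-1)$-good. Follow a trip across this ring. Repeatedly take the grid point $z_i$ nearest to the current position, and run until the trip leaves $B(z_i,2r')$. The $i$th stretch costs at least $K^{-\varepsilon(k-1)}a(z_i,r')$.

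Consecutive centres are at distance between $1.75r'$ and $2.5r'$. So their circuits intersect, and the union of the circuits crosses the middle third of the ring. It follows that $\sum_ia(z_i,r')\ge K^{-\varepsilon}a(z,r)$. Hence $(z,r)$ is $k$-good.

**3. Distant children are nearly independent.** In the remaining case there are ten bad children, at mutual distances at least $r/30$. Fix ten such centres $z_i$. Condition both fields outside the disks $B(z_i,r/100)$. Inside these disks, they are independent zero-boundary fields plus harmonic functions. Except with probability $Ce^{-cK^2}$, these functions oscillate by at most 1 on $B(z_i,8r')$.

By (F4), the goodness of a child depends only on the fields in $B(z_i,4r')$, up to the constants they are defined modulo. So by the Cameron–Martin theorem, its conditional failure probabilities $p$ and $p'$, for any two such choices of harmonic functions, satisfy $p^2\le Cp'$. Averaging over the second choice gives $p\le C\sqrt{q_{k-1}}$. Therefore
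$$q_k\le\tfrac12K^{-6}+CK^{20}\big(q_{k-1}^5+e^{-cK^2}\big).$$
For $K$ large, $q_{k-1}\le K^{-6}$ implies $q_k\le K^{-6}$. ∎

### 5.3 The lower bound

Let $N=\lfloor n/\ln n\rfloor$. We use the fact stated at the end of Section 4.3. Take the left branches of $\lfloor\sqrt n/\ln^{1/4}n\rfloor$ consecutive cells, and restore their lenses as in Lemma 6. W.h.p. they can be coupled with an initial part, longer than $2N$, of the infinite word of Section 4.1.

By the strong approximation theorem [28], we couple $(L,Y)$ on $[0,2N]$ with a Brownian motion, with error at most $\ln^2N$ w.h.p. By (F1) and scaling, we identify the time $s$ with the point $\eta(s/N-1)$. Fix $\varepsilon>0$, and let $x=\lfloor N^\varepsilon\rfloor$.

Among the pruned letters in $[0,2N]$, *link* each letter to its parent and each bud to its matching leaf. An edge of $M_n$ is made of at most three links. Suppose that two linked letters start at times $s<t$. Then one coordinate has some value $y$ at $s$, is at most $y+2$ at $t$, and is at least $y$ at all surviving times in between.

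Call a maximal lens in $[s,t]$ *deep* if this coordinate goes below $y-x$ inside it. This can only happen for $Y$.

**1. W.h.p. every link has at most $N^{O(\varepsilon)}$ deep lenses.** Consider the probability that $Y$ drops by $z$ from its starting value within one of the first $z$ branches. By Lemma 7, as $z\to\infty$ it has the same limit in $(0,1)$ with and without pruning. So, given that an unpruned branch drops by $z$, its pruned version fails to do so with probability $o(1)$. Let $\theta=o(1)$ bound this probability for all $z\ge x$.

Fix a time and a level $y$, and read the successive complete branches from that time. They are independent. The probability that $m$ of them go below $y-x$, before any pruned one goes below $y$, is at most $\theta^m$. For $m=\lceil\varepsilon\ln N\rceil$, this is smaller than any power of $N$. So w.h.p. it happens for no time and no level.

The same holds in the other direction. Indeed, the first $2N$ branches have total length at most $N^3$ w.h.p., and their mirror image has the same law. We apply the argument to this mirror image, with rises in place of drops.

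Now take a deep lens of a link. Among the branches hanging from its ancestral line, at most $m+1$ on each side contain another deep lens of this link. Here the top-level branches are regarded as siblings. A tree in which every path from the root has at most $j$ side branches has at most $2^j$ leaves. So there are at most $2^{2m+2}$ deep lenses.

**2. The cost of a link.** Cut $[s,t]$ at the first and last visits of $y-x$ in each deep lens. The parts inside deep lenses will be free jumps. On each other part, the Brownian coordinate stays above $y-2x$, and it starts and ends below $y+2x$.

Cover greedily, by intervals of length $x^2$, the times of such a part at which this coordinate is at most $y+2x$. During each interval, it goes below $y-2x$ with conditional probability at least $c$. So w.h.p. $\ln^2N$ intervals suffice, for all starting times and levels.

Successive intervals are joined by excursions above $y+2x$. By (F1), their images under $\eta$ intersect. By (F2), each image has $\mathsf D$-diameter at most $(x^2/N)^{1/d-\varepsilon}$. With step 1, every link therefore gives a trip of cost at most $N^{-1/d+O(\varepsilon)}$.

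A deep lens has length at least $x$, which is much larger than $\ln^4N$. So its image is a $\delta$-set for any fixed $\delta$, once $N$ is large. Its Euclidean diameter is $o(1)$, by Lemma 7. It is also at least $N^{-C}$, since the quantum area of a disk is locally bounded by a power of its radius.

**3. Conclusion.** Follow a geodesic of $M_n$ to the root, starting from the first pruned letter after time $N$. It gives a sequence of links, which starts at a point tending to $0$. Stop this sequence just before it leaves the letters of $[0,2N]$.

At that time $s$, one coordinate is minimal among the surviving times of $[0,s]$ or of $[s,2N]$. By Lemma 7 and (F1), the corresponding point is within $o(1)$ of $\eta(\mathbb R\setminus(-1,1))$. This set is at positive distance from $0$. So for $r$ small, with probability close to 1, the links yield a trip from $B(0,r)$ to the complement of $B(0,2r)$.

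Apply Lemma 10 with the smallest $k$ such that $rK^{-k-1}<N^{-C}$. The trip costs at least $N^{-O(\varepsilon)}$. By step 2, it uses at least $N^{1/d-O(\varepsilon)}$ links. Since $\varepsilon$ is arbitrary, $\operatorname{diam}M_n\ge n^{1/d-o(1)}$ in probability. This completes the proof of Theorem 1(b). ∎

## 6. Final comments and prospects

Theorem 1 shows that the phase $u<0$ has the same mating-of-trees limit and the same distance exponent as spanning trees. We expect that $M_n$ also converges to the $\sqrt2$-LQG sphere as a metric space, with a logarithmic correction to the scale. We have not proved this.

Theorem 2 concerns the tour and the sizes of the trees, not the graph distance. It would be interesting to construct a metric associated with $\mathbf Z^\lambda$. It should have dimension $d$ at small scales and resemble the Brownian sphere at large ones.

Finally, we have treated only quartic maps. With odd degrees, subtrees of charge 0 become active, and the pruning of Section 4 acquires signed weights. The cubic case therefore needs a further idea.
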